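\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Ps}{\mathbf{P}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\Li}{\mathbf{L}}
\newcommand{\str}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\ra}{\rightarrow}

\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}[Lem]{Proposition}
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Cor}[Lem]{Corollary}
\newtheorem{Ass}[Lem]{Assumption}
\theoremstyle{definition}
\newtheorem{Def}[Lem]{Definition}
\newtheorem{Rem}[Lem]{Remark}

\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\NL}{NL}
\DeclareMathOperator{\NS}{NS}
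\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Double planes and sums of three squares]{Special Noether-Lefschetz loci of double planes and sums of three squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the dimension of the set of real ternary forms of given degree that are sums of three squares of rational functions. We also prove that the Noether-Lefschetz locus of double planes of given degree has only finitely many special components.
\end{abstract}

\maketitle

\section{Introduction}
Let $P=\C[x,y,z]$, and let $P_k$ be the space of forms of degree $k$. For $m\geq 1$ let $Q_m$ be the set of real forms $f\in P_{2m}$ that are sums of three squares of rational functions, i.e., for which
\[ r^2f=a^2+b^2+c^2 \]
has a solution in real forms with $r\neq 0$. Hilbert proved that four squares suffice for every non-negative ternary form \cite{Hil93}, and that three suffice if $m\leq 2$ \cite{Hil88}. Cassels, Ellison and Pfister \cite{CEP} found a non-negative sextic outside $Q_3$. Colliot-Th\'el\`ene \cite{CT} used the Noether-Lefschetz theorem to show that $Q_m$ has empty interior for $m\geq 3$. Benoist \cite{Ben} proved that $Q_m$ is nevertheless dense in the cone of non-negative forms.

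The set $Q_m$ is a countable union of semialgebraic sets, one for each degree of the denominator $r$. Let $\dim Q_m$ be the maximum of their dimensions. Our first result gives this number.

\begin{Thm}\label{MainSquares} For every $m\geq 1$ we have
\[ \dim Q_m=\frac{3m(m+3)}{2}=\dim P_{2m}-\frac{(m-1)(m-2)}{2}. \]
\end{Thm}

This is also the dimension of the set of sums of three squares of \emph{forms} of degree $m$. So denominators make that set dense, but they do not raise its dimension. No smoothness assumption is made on $f$. As far as we know, the best earlier upper bound is the one in \cite{CT}, which says that the codimension is positive. For forms defining a smooth curve, the method of \cite{Green88} gives codimension at least $m-2$.

Theorem~\ref{MainSquares} comes from a statement about the complex double planes
\[ X_f\colon\; w^2=f(x,y,z) \quad \mbox{in } \Ps(1,1,1,m). \]
Let $\U\subset P_{2m}$ be the set of $f$ for which $X_f$ is smooth. These surfaces have geometric genus $p=(m-1)(m-2)/2$. For a non-zero primitive class $\lambda\in \NS(X_f)\otimes\Q$, let $\NL(\lambda)$ be the germ at $f$ of the locus where $\lambda$ remains of type $(1,1)$. It is defined by $p$ equations, and each of its irreducible components is a branch of an irreducible algebraic subvariety of $\U$ (see \cite{CDK}). We call these subvarieties, with their reduced structure, the \emph{components of the Noether-Lefschetz locus}. A component is \emph{special} if its codimension is less than $p$.

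\begin{Thm}\label{MainSupport} Suppose $m\geq 4$. Let $Z\subset \U$ be an irreducible subvariety of codimension less than $p$. Then for very general $f\in Z$ there is a canonical divisor on $X_f$ whose irreducible components span $\NS(X_f)\otimes \Q$.
\end{Thm}

\begin{Cor}\label{MainHarris} Suppose $m\geq 4$. Then the Noether-Lefschetz locus in $\U$ has only finitely many special components.
\end{Cor}

Special components exist for all $m\geq 4$, and Theorem~\ref{MainSupport} fails in codimension $p$ (see Proposition~\ref{examples}).

For surfaces in $\Ps^3$ the finiteness of the set of special components was conjectured by Harris (see \cite[p.~301]{Green89}). The stronger statement, that the extra class is supported on a canonical divisor, is attributed to Green and Ciliberto. Voisin proved Harris's conjecture in degree 5 \cite{Voi89}, and for reduced components in degrees 6 and 7 \cite{Voi90}. She then disproved it in large degrees divisible by 4 \cite{Voi91}. Baldi, Klingler and Ullmo \cite{BKU} showed that the special components are not Zariski dense, and they note that their method extends to weighted projective spaces. The two results above say that for double planes both conjectures hold in every degree. They include the components along which $\NL(\lambda)$ is non-reduced.

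The proof has three steps. The first is algebraic. We show that if $T\subset P_{2m}$ has codimension less than $p$, then there is a non-zero form $\omega$ of degree $m-3$ with $\omega P_{2m}\subset TP_{m-3}$. In the second step we take for $T$ the tangent space to $Z$, and we show that the periods of $\lambda$ are constant on the affine space $f+\omega^2P_6$. The idea of finding such affine spaces in a special component is due to Voisin \cite{Voi90}, and second derivatives of periods were used by Maclean \cite{Mac}. Here we use derivatives of all orders, which removes the need for reducedness. In the third step a monodromy argument on this affine space shows that $\lambda$ is supported on $\omega=0$.

For Theorem~\ref{MainSquares} we use the observation in \cite{CT} that a representation of $f$ by three squares gives a line bundle which is invariant under complex conjugation but is not defined over $\R$. We show that such a bundle cannot exist in the situation just described.

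Section~\ref{Prel} fixes the notation and contains a lemma on families of singular curves. Sections~\ref{Mult}, \ref{Per} and~\ref{Mon} carry out the three steps. In Section~\ref{Spec} we deduce Theorem~\ref{MainSupport} and Corollary~\ref{MainHarris}. The two inequalities in Theorem~\ref{MainSquares} are proved in Sections~\ref{Lower} and~\ref{Upper}. Section~\ref{Concl} lists some questions that remain.

\section{Definitions and notation}\label{Prel}
Unless stated otherwise we assume $m\geq 3$, and we write
\[ d=2m,\qquad t=m-3,\qquad s=d+t. \]
Thus $p=\dim P_t$, $d=2t+6$ and $s=3t+6$. A product of spaces of forms denotes the span of the products.

\begin{Def} For a linear functional $\theta\in P_k^\vee$ and $g\in P_i$, let $g\theta\in P_{k-i}^\vee$ be the functional $v\mapsto \theta(gv)$. For a subspace $W\subset P_k^\vee$, let $\Ann W$ be the homogeneous ideal of all $g$ with $gW=0$. For a homogeneous ideal $I$, put $h_I(j)=\dim (P/I)_j$.
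\end{Def}

If $\theta\neq 0$, then $P/\Ann\theta$ is an Artinian Gorenstein ring with socle in degree $k$.

Let $f\in P_d$ be square-free. We recall the canonical resolution of $X_f$ (see \cite[III.7 and V.22]{BHPV}). Blow up a singular point of the branch curve, of multiplicity $\mu_1$, and subtract $2\lfloor \mu_1/2\rfloor$ times the exceptional curve from the total transform. Repeat this with the new branch curve until it is smooth. Let $\widetilde{\Ps}$ be the resulting surface, let $E_i^*\subset\widetilde{\Ps}$ be the total transform of the $i$-th exceptional curve, and let $H$ be the pull-back of a line. Put
\[ n_i=\lfloor \mu_i/2\rfloor\geq 1,\qquad N=\sum n_iE_i^*,\qquad K=\sum E_i^*. \]
Then $K$ is the relative canonical divisor and $N\geq K$. The form $f$ defines a section $\tilde f$ of $2(mH-N)$ with smooth zero locus. The corresponding double cover $S_f$ of $\widetilde{\Ps}$ is a resolution of $X_f$. The words \emph{invariant} and \emph{anti-invariant} refer to the involution $w\mapsto -w$.

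\begin{Def} For an exceptional curve $E$, let $v_E$ be the order of vanishing along $E$. Let $\fa=\fa(f)$ be the homogeneous ideal of forms $g$ with $v_E(g)\geq v_E(N)$ for all exceptional curves $E\subset \widetilde{\Ps}$. A form $g$ is \emph{adjoint} if $v_E(g)\geq v_E(N-K)$ for all these $E$.
\end{Def}

The ideal $\fa$ is the saturated ideal of a finite scheme, whose support is the singular locus of $f=0$. Let $\Omega=x\,dy\wedge dz+y\,dz\wedge dx+z\,dx\wedge dy$. If $a\in P_t$ is adjoint, then $a\Omega/w$ is a holomorphic 2-form on $S_f$.

\begin{Ass}\label{ass} In the rest of this section and in Sections~\ref{Per} and~\ref{Mon}, $Z\subset P_d$ is an irreducible subvariety of codimension less than $p$, whose general member is square-free. \end{Ass}

Write $T=T_f\subset P_d$ for the tangent space to $Z$ at $f$. There is a smooth dense open set $Z^\circ\subset Z$ with the following two properties. First, the dimensions of $\fa_t$, $\fa_d$ and $TP_t$ are constant on $Z^\circ$. Second, consider the blow-ups leading to $\widetilde{\Ps}$, followed by further blow-ups that give the total transform of $f=0$ normal crossings. Locally on $Z^\circ$ these can be made along sections, so that we obtain a relative normal crossing divisor.

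We fix a small ball $\B\subset Z^\circ$. Let $\partial_i$ be its coordinate vector fields, and let $f_i=\partial_i f$. The forms $f_i$ are a basis of $T$.

\begin{Lem}\label{derlem} Let $v$ be the valuation of one of the exceptional curves in this family. Let $\fm$ be the ideal of its image in $\Ps^2$, and let $A(v)-1$ be its coefficient in the relative canonical divisor. Let $g$ be a holomorphic family of forms on an open subset of $\B$, with $v(g)\geq n$ everywhere. Then
\[ v(\partial_i g)\geq n+v(\fm)-A(v). \]
\end{Lem}

\begin{proof} We may assume that there is a single parameter $\tau$. Let $x,y$ be affine coordinates on $\Ps^2$, and let $(x_0(\tau),y_0(\tau))$ be the image of the exceptional curve. Near a general point of the exceptional divisor let $e$ be its equation, and consider differential forms with logarithmic poles along $e=0$. The functions $x-x_0$ and $y-y_0$ are divisible by $e^{v(\fm)}$, and $dx_0\wedge dy_0=0$. Hence $dx\wedge dy\in e^{v(\fm)}\Omega^2(\log)$. We also have $dg\in e^n\Omega^1(\log)$, while $d\tau\wedge dx\wedge dy$ generates $e^{A(v)}\Omega^3(\log)$. Now use $dg\wedge dx\wedge dy=(\partial g/\partial\tau)\,d\tau\wedge dx\wedge dy$.
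\end{proof}

\begin{Cor}\label{dercor} We have $T\subset \fa_d$. If $a$ is a holomorphic family of elements of $\fa_t$, then $\partial_i a$ is adjoint.
\end{Cor}

\begin{proof} By Lemma~\ref{derlem}, differentiation lowers $v_E$ by at most $v_E(K)$. Moreover $v_E(f)\geq 2v_E(N)$ and $N\geq K$.
\end{proof}

\section{Multiplication of ternary forms}\label{Mult}
This section is auxiliary, and only Corollary~\ref{multcor} is used later. The integers $t$ and $s$ are arbitrary until that corollary. The inequality we need would follow from the weak Lefschetz property for Gorenstein rings of codimension three (compare \cite{BMMNZ}). We do not assume this property, and multiply by a matrix of linear forms instead. The passage to the syzygy bundle is as in \cite{HMNW}, and the use of its exterior powers is as in Hoppe's criterion \cite{Hop}.

\begin{Lem}\label{matrix} Let finitely many non-zero functionals $\theta\in P_{2j-1}^\vee$ be given, where $j\geq 1$ may depend on $\theta$. Let $C$ be a general plane curve of sufficiently large and divisible degree. Then there is a non-zero vector bundle $\F$ on $C$ with a resolution
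\[ 0\ra \str(-1)^n\stackrel{M}{\ra}\str^n\ra \F\ra 0 \]
on $\Ps^2$, such that $M\colon A_{j-1}^n\ra A_j^n$ is injective for each of the rings $A=P/\Ann\theta$.
\end{Lem}

\begin{proof} Fix one $\theta$ and put $c=j+1$. The minimal free resolution of $A$ is self-dual. After sheafifying and twisting by $c$, it gives exact sequences of vector bundles
\[ 0\ra\str(-c)\ra F'\ra \G\ra 0,\qquad 0\ra \G\ra F\ra \str(c)\ra 0. \]
Here $F$ and $F'$ are sums of line bundles, $\deg \G=0$, all entries of $\str(-c)\ra F'$ are non-zero, and $H^1(\G(k))=A_{c+k}$.

Let $\G^+$ be the part of the Harder-Narasimhan filtration of $\G$ with positive slopes. It is reflexive, hence locally free. Let $F^+$ be the sum of the summands of $F'$ of positive degree. We claim that $F^+\ra \G^+$ is an isomorphism. If it were not injective, then $\str(-c)\subset F^+$. This would force $F^+=F'$ and $\deg\G>0$, which is false.

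Suppose that $\G^+$ has rank $k>0$ and degree $e$. Its determinant gives a non-zero section of $\bigwedge^k\G(-e)$. We have exact sequences
\[ \textstyle 0\ra (\bigwedge^{k-1}\G)(-c)\ra \bigwedge^kF'\ra \bigwedge^k\G\ra 0, \]
\[ \textstyle 0\ra \bigwedge^{k-1}\G\ra \bigwedge^{k-1}F\ra (\bigwedge^{k-2}\G)(c)\ra 0. \]
The obstruction to lifting our section to $(\bigwedge^kF')(-e)$ lies in $H^1((\bigwedge^{k-1}\G)(-c-e))$. By the second sequence this group is a quotient of $H^0((\bigwedge^{k-2}\G)(-e))$, which is zero if $k=1$. If $k\geq 2$, then the maximal slope of $\bigwedge^{k-2}\G$ is the sum of the $k-2$ largest slopes of $\G$, counted with multiplicity. This sum is less than $e$, so the group is again zero. Hence $\bigwedge^kF'$ has a summand of degree at least $e$, and therefore $\deg F^+\geq e$. Every quotient of $\G^+$ of positive rank has positive degree. So $F^+$ and $\G^+$ have the same rank and degree, which proves the claim.

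By Flenner's theorem \cite{Fle}, the Harder-Narasimhan factors of $\G/\G^+$ restrict to semistable bundles $\mathcal{V}$ on $C$. We take $\deg C$ divisible by their ranks. Then each $\mathcal{V}$ has non-positive integral slope, so $\mathcal{V}(\Delta)$ has degree zero for some effective divisor $\Delta$. The direct sum of $\str_C$ and all these $\mathcal{V}(\Delta)$, for all $\theta$, is semistable. By a theorem of Faltings \cite[Theorem I.2]{Fal}, its tensor product with some non-zero bundle on $C$ has no cohomology. Call this bundle $\F(-1)$. Then
\[ H^0(\F(-1))=H^1(\F(-1))=0,\qquad H^0((\G/\G^+)\otimes\F(-1))=0. \]
The first two equalities imply that $\F$ has a linear resolution as in the statement \cite[Proposition 1.11]{Bea}. The kernel of $M$ on $A_{j-1}^n$ is the image of
\[ H^0(\G\otimes\F(-1))\ra H^1(\G(-2))^n. \]
By the third equality this map factors through $H^1(\G^+(-2))^n$, which is zero by the claim.
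\end{proof}

Part (2) of the next lemma is an analogue of a theorem of Davis \cite{Dav} on points in the plane. Its proof uses the growth estimate for submodules of full rank over a polynomial ring in two variables from \cite[Section 8]{Klo}, together with the case of equality.

\begin{Lem}\label{davis} Let $W\subset P_e^\vee$ with $e\geq 2t+1$. Put $\fu=\Ann W$ and $\delta_j=h_\fu(j)-h_\fu(j-1)$.
\begin{enumerate}
\item Suppose $0\leq j\leq t+1$. Then $\delta_j\geq 0$. If $\delta_j=0$, then $\delta_i\leq 0$ for all $i\geq j$.
\item Suppose $j\leq t$ and $\fu_j\neq 0$. Then $\delta_{j+1}\leq \delta_j$. If equality holds, then the greatest common divisor of $\fu_j$ has degree $\delta_j$.
\end{enumerate}
\end{Lem}

\begin{proof} Let $R=P/\fu$. For $1\leq j\leq t+1$, every non-zero element of $R_{j-1}$ has a non-zero multiple in $R_{2j-1}$. Apply Lemma~\ref{matrix} to bases of the spaces $R_{2j-1}^\vee$. We find that $M\colon R_{j-1}^n\ra R_j^n$ is injective for $j\leq t+1$. Let $\mathcal{M}$ be the cokernel of $M$ on $P^n$, so that $\mathcal{M}_j=H^0(\F(j))$. Then
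\[ \dim (\mathcal{M}/\fu\mathcal{M})_j=n\delta_j \quad\mbox{for } 0\leq j\leq t+1. \]
The module $\mathcal{M}/\fu\mathcal{M}$ is generated in degree zero. If it vanishes in degree $j$, then $M\colon R_{i-1}^n\ra R_i^n$ is surjective for all $i\geq j$. This proves (1).

For (2), let $a$ be the greatest common divisor of $\fu_j$ and let $\alpha=\deg a$. We may assume that $\deg C>t$, and that $C$ avoids $(1:0:0)$ and the finitely many base points of $a^{-1}\fu_j$. Let $\pi\colon C\ra\Ps^1$ be given by $(y:z)$. As $\F(-1)$ has no cohomology, $\pi_*\F=\str^n$. Put $V=\fu_j\mathcal{M}_0=(\fu\mathcal{M})_j$. The subsheaf $\E\subset \pi_*\F(j)$ generated by $V$ has rank $n$. The kernel $\mathcal{N}$ of $V\otimes\str\ra\E$ is a sum of $\dim V-n$ line bundles of negative degree. Hence
\[ \dim(\fu\mathcal{M})_{j+1}\geq \dim (yV+zV)=2\dim V-h^0(\mathcal{N}(1))\geq \dim V+n. \]
Since $\dim\mathcal{M}_j=n(j+1)$, this gives $\delta_{j+1}\leq\delta_j$.

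Suppose that equality holds. Then all summands of $\mathcal{N}$ have degree $-1$, so $V=H^0(\E)$. Moreover $xV\subset yV+zV$. So $\E$ is the direct image of the $\str_C$-module generated by $V$, which is $a\F(j-\alpha)$. It follows that $\dim V=n(j-\alpha+1)$, i.e., $\delta_j=\alpha$.
\end{proof}

\begin{Prop}\label{subadd} Let $\theta\in P_s^\vee$ with $s\geq 3t+1$, and let $I=\Ann\theta$. Let $U,U'\subset P_t$ be subspaces with $UU'\theta=0$. Then
\[ h_I(t)\leq \codim U+\codim U'. \]
\end{Prop}

\begin{proof} Take a counterexample with $t$ minimal. After enlarging $U$ and $U'$ we may assume that $U=\fu_t$ and $U'=\fu'_t$, where $\fu=\Ann(U'\theta)$ and $\fu'=\Ann(U\theta)$. Lemma~\ref{davis} applies to both ideals, with $e=s-t$. Let $\delta_j$ and $\delta_j'$ be the first differences of their Hilbert functions. We have
\[ h_\fu(s-t)=\dim U'\theta=h_I(t)-\codim U'>h_\fu(t). \]
So $\delta_{t+1}\geq 1$ by Lemma~\ref{davis}(1). In the same way $\delta'_{t+1}\geq 1$.

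Call $j\leq t$ \emph{flat} for $\fu$ if $\fu_j\neq 0$ and $\delta_{j+1}=\delta_j$. By Lemma~\ref{davis}(2), for every $0\leq j\leq t$ we have
\begin{equation}\label{flat}
\delta_j=j+1\quad\mbox{or}\quad \delta_j>\#\{i \mid j\leq i\leq t,\; i \mbox{ is not flat for } \fu\}.
\end{equation}
The same holds for $\fu'$. If neither ideal has a flat index, then $h_\fu(t)$ and $h_{\fu'}(t)$ are both at least
\[ \sum_{j=0}^t\min(j+1,t+1-j)=\left\lfloor \frac{(t+2)^2}{4}\right\rfloor\geq \frac12\dim P_t, \]
which is a contradiction.

So let $k=t-r$ be the largest index that is flat for one of the ideals, say for $\fu$. Let $a$ be the greatest common divisor of $\fu_k$. Its degree is $\alpha=\delta_k$, and $1\leq \alpha\leq k$. For $j\leq k$ we have $h_\fu(j)=h_{(a)}(j)+h_{\fu:a}(j-\alpha)$. So the first difference of $h_{\fu:a}$ vanishes at $k-\alpha$. Lemma~\ref{davis}(1), applied to $\fu:a=\Ann(aU'\theta)$ with $t-\alpha$ in place of $t$, gives
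\[ h_{\fu:a}(t-\alpha)\leq h_\fu(k)-h_{(a)}(k). \]
By minimality the proposition holds for $a\theta$ and the subspaces $(\fu:a)_{t-\alpha}$ and $\fu'_{t-\alpha}$. Therefore
\[ h_I(t)\leq h_{(a)}(t)+h_{I:a}(t-\alpha)\leq r\alpha+h_\fu(k)+h_{\fu'}(t-\alpha). \]
From (\ref{flat}) and $\alpha\leq t-r$ we obtain $\delta_{t+1-l}\geq l$ for $1\leq l\leq r$, and $\delta'_{t+1-l}\geq \min(l,r)$ for $1\leq l\leq\alpha$. (For $\delta$ the second alternative in (\ref{flat}) applies, because $\fu_k\neq 0$.) Adding these inequalities gives
\[ h_\fu(t)-h_\fu(k)+h_{\fu'}(t)-h_{\fu'}(t-\alpha)\geq \frac{r(r+1)}2+r\alpha-\frac{r(r-1)}2\geq r\alpha. \]
Hence $h_I(t)\leq h_\fu(t)+h_{\fu'}(t)$, which is again a contradiction.
\end{proof}

We now return to $t=m-3$, $d=2m$ and $s=3t+6$.

\begin{Cor}\label{multcor} Let $T\subset V_0\subset P_d$ and $U_0\subset P_t$ be subspaces with $U_0P_{d-t}\subset V_0$. Put $U=\{a\in U_0\mid aP_d\subset TP_t\}$. Then
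\[ \dim U_0/U\leq \dim V_0/T. \]
\end{Cor}

\begin{proof} Let $\theta\in P_s^\vee$ and let $W\subset P_t$ be a subspace. The codimension of $W'=(\Ann W\theta)_t$ in $P_t$ equals $\dim WP_{d-t}\theta$. Proposition~\ref{subadd}, applied to $W+(\Ann\theta)_t$ and $W'$, gives
\[ \dim W\theta\leq \dim WP_{d-t}\theta. \]
Let $\theta_1,\dots,\theta_n$ be a basis of $(TP_t)^\perp\subset P_s^\vee$. Put $U_i=U_{i-1}\cap\Ann\theta_i$ and $V_i=V_{i-1}\cap\Ann\theta_i$. Then $U_iP_{d-t}\subset V_i$ for all $i$. The above inequality shows that $\dim U_{i-1}/U_i\leq \dim V_{i-1}/V_i$. Finally, $U_n=U$ and $V_n\supset T$.
\end{proof}

\section{Periods}\label{Per}
For $f\in\B$ let $X_f^\circ\subset X_f$ be the open set where $w\neq 0$. It is also an open subset of $S_f$.

\begin{Def} A class $\lambda\in H^2(S_f,\Q)$ is \emph{primitive} if it is anti-invariant and orthogonal to all curves contracted by $S_f\ra X_f$.
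\end{Def}

For smooth $X_f$ this is the usual notion. Each component of $S_f\setminus X_f^\circ$ is either contracted or invariant. Hence a primitive class is Poincar\'e dual to a cycle $\gamma\in H_2(X_f^\circ,\Q)$.

A compact cycle $\gamma$ in $X_f^\circ$ can be moved to $X_{f'}^\circ$, for every $f'\in P_d$ close to $f$, by multiplying $w$ by $\sqrt{f'/f}$. For $j\geq 0$ we define $\ell_j\in P_{t+jd}^\vee$ by
\[ \ell_j(v)=\int_\gamma \frac{v\,\Omega}{w^{2j+1}}. \]
This functional is a holomorphic function of $f'$. Its derivative in the direction $g\in P_d$ is
\begin{equation}\label{GM} \partial_g\ell_j=-\left(j+\tfrac12\right)g\,\ell_{j+1}. \end{equation}
The families $X_f^\circ$ and $S_f$ are topologically trivial over $\B$. So $\gamma$ and the $\ell_j$ extend over all of $\B$. Put
\[ U(f,\gamma)=\{\omega\in\fa_t\mid \ell_1(\omega\fa_d)=0 \mbox{ and } \omega P_d\subset TP_t\}. \]

\begin{Def} We call $f\in\B$ \emph{generic} if the following two conditions hold. Every class in $H^2(S_f,\Q)$ of type $(1,1)$ is of type $(1,1)$ on all of $\B$. For every $\gamma$, the function $\dim U(\cdot,\gamma)$ on $\B$ takes its minimal value at $f$.
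\end{Def}

The points that are not generic form a countable union of proper analytic subsets of $\B$. In the rest of this section $f$ is generic, $\lambda$ is a primitive class of type $(1,1)$ on $S_f$, and $\gamma\in H_2(X_f^\circ,\Q)$ is dual to $\lambda$.

\begin{Prop}\label{exists} We have $\ell_1(T\fa_t)=0$ and $U(f,\gamma)\neq 0$.
\end{Prop}

\begin{proof} Extend $a\in\fa_t$ to a holomorphic family of elements of $\fa_t$. By Corollary~\ref{dercor} both $a$ and $\partial_ia$ are adjoint. Since $\lambda$ remains of type $(1,1)$, we have $\ell_0(a)=\ell_0(\partial_ia)=0$ identically. Differentiating the first equation gives $\ell_1(f_ia)=0$, by (\ref{GM}).

Let $U_0\subset\fa_t$ and $V_0\subset \fa_d$ be the two kernels of the pairing $\fa_t\times\fa_d\ra\C$ defined by $\ell_1$. Then $T\subset V_0$ and $U_0P_{d-t}\subset V_0$. We have $\dim \fa_t/U_0=\dim\fa_d/V_0$, and the Hilbert function of a finite scheme is non-decreasing. Hence $\codim U_0\leq\codim V_0$. Corollary~\ref{multcor} now gives
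\[ \codim_{P_t} U(f,\gamma)\leq \codim_{P_d} T<p=\dim P_t. \qedhere \]
\end{proof}

\begin{Prop}\label{constant} Let $\omega\in U(f,\gamma)$. Then for all small $h\in P_6$ the functional $\ell_0$ has the same value at $f+\omega^2h$ as at $f$.
\end{Prop}

\begin{proof} Since $f$ is generic, $\omega$ extends to a holomorphic section of $U(\cdot,\gamma)$ on a ball around $f$ in $\B$. We prove by induction on $j\geq 1$ that on this ball
\begin{equation}\label{claim} \ell_j(\omega^{2j-1}b)=0\quad\mbox{for all } b\in\fa_{d+6(j-1)}. \end{equation}
For $j=1$ this is part of the definition of $U$.

Assume (\ref{claim}) for some $j$. As $\omega\in\fa$, we have $\ell_j(\omega^{2j}v)=0$ for all $v\in P_{t+6j}$. Differentiating gives
\begin{equation}\label{diff} \left(j+\tfrac12\right)\ell_{j+1}(\omega^{2j}f_iv)=2j\,\ell_j(\omega^{2j-1}v\,\partial_i\omega). \end{equation}
Fix a point of the ball, and let $b\in\fa_{d+6j}$ at this point. Choose $b'\in P_d$ which is non-zero on the support of $\fa$ at this point. We regard $b$ and $b'$ as constant families. We have $\omega P_d\subset TP_t$, and $TP_t$ has constant dimension. So locally there are holomorphic families of forms $v_i$ and $v_k'$ with
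\[ \omega b=\sum_i v_if_i,\qquad \omega b'=\sum_k v_k'f_k. \]
Differentiate these two identities. Modulo the ideal generated by $T$ we obtain
\[ b'\sum_i v_i\,\partial_i\omega\equiv\sum_{i,k}v_iv'_k\,\partial_i\partial_kf\equiv b\sum_k v'_k\,\partial_k\omega. \]
At the chosen point $T\subset\fa$ and $b\in\fa$. By the choice of $b'$ it follows that $\sum v_i\,\partial_i\omega\in\fa$. Now take $v=v_i$ in (\ref{diff}) and sum over $i$. The right hand side vanishes by (\ref{claim}). Hence $\ell_{j+1}(\omega^{2j+1}b)=0$, which completes the induction.

In particular $\omega^{2j}\ell_j=0$ for all $j\geq 1$. By (\ref{GM}), the value of $\ell_0$ at $f+\omega^2h$ is given by the Taylor series
\[ \sum_{j\geq 0}\binom{-1/2}{j}h^j\omega^{2j}\ell_j, \]
in which only the first term survives.
\end{proof}

\section{Monodromy}\label{Mon}
Let $f$, $\lambda$ and $\gamma$ be as in Section~\ref{Per}, and fix a non-zero $\omega\in U(f,\gamma)$. The plane curve $D=\{\omega=0\}$ contains the singular points of $f=0$.

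For $h\in P_6$ write $X_h=X_{f+\omega^2h}$. Since $\omega\in\fa$, it defines a section $\tilde\omega$ of $tH-N$ on the surface $\widetilde{\Ps}$ belonging to $f$. Let $S_h$ be the double cover of this same surface defined by $\tilde f+\tilde\omega^2h$. For $h$ in a Zariski open neighbourhood of $0$ the surface $S_h$ is smooth, and is a resolution of $X_h$. For small $h$ we identify the cohomology of $S_h$ with that of $S_0=S_f$. The class $\lambda$ on $S_h$ is dual to the cycle $\gamma$, moved as in Section~\ref{Per}.

Let $\Li$ be the total space of $\str(m)$ over $\Ps^2\setminus D$, with fiber coordinate $w$. Let $Y_h\subset\Li$ be the surface $w^2=f+\omega^2h$. It is the part of $S_h$ lying over $\Ps^2\setminus D$. Let $\Gamma\subset\Ps^{28}$ be the cone $\Ps(1,1,1,6)$ over the sextic Veronese surface, with last coordinate $u$. The hyperplane sections of $\Gamma$ that miss the vertex are given by $u=h$, with $h\in P_6$. Their inverse images under
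\begin{equation}\label{cone} \Li\ra\Gamma,\qquad u=(w^2-f)/\omega^2 \end{equation}
are the surfaces $Y_h$.

\begin{Lem}\label{radon} Let $\mathcal{H}_h\subset H^2(S_h,\C)$ be the space of anti-invariant classes orthogonal to the curves contracted by $S_h\ra X_h$. Over a dense Zariski open set $\Lambda\subset P_6$, these spaces form a semisimple local system with at most one non-constant irreducible summand.
\end{Lem}

\begin{proof} Semisimplicity follows from \cite[4.2.6]{Del}. The space $\mathcal{H}_h$ is the anti-invariant part of the intersection cohomology group $IH^2(X_h,\C)$. The double cover $w^2=f+\omega^2u$ defines a local system of rank one on an open part of $\Gamma$. Its intersection complex $\mathcal{K}$ is a simple perverse sheaf on $\Ps^{28}$. For general $h$, the cohomology of $\mathcal{K}$ on the hyperplane $u=h$ is the anti-invariant part of $IH^*(X_h,\C)$, up to a shift. So $\mathcal{H}$ is the restriction of a cohomology sheaf of the Radon transform of $\mathcal{K}$.

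By a theorem of Brylinski (\cite[\S5]{Bry}, see also \cite[Chapter IV]{KW}), the Radon transform is perverse up to constant sheaves. It induces an equivalence between the categories of perverse sheaves modulo constant ones on a projective space and on its dual. Hence the transform of $\mathcal{K}$ has only one non-constant simple constituent.
\end{proof}

\begin{Prop}\label{support} The restriction of $\lambda$ to $H^2(Y_h,\Q)$ is zero for all small $h\in\Lambda$, and also for $h=0$.
\end{Prop}

\begin{proof} Fix a small $h\in\Lambda$. Then $\lambda\in\mathcal{H}_h$, because $\gamma$ avoids the contracted curves. Let $\mathcal{V}\subset\mathcal{H}$ be the local subsystem generated by $\lambda$. The form $\eta=\omega\Omega/w$ is holomorphic on every smooth member of our family. By Proposition~\ref{constant} its pairing with $\lambda$ is zero near $0\in P_6$. By analytic continuation $\eta$ is orthogonal to $\mathcal{V}$ on all of $\Lambda$.

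Suppose that $\mathcal{V}$ is not constant. Then $\mathcal{H}/\mathcal{V}$ is constant by Lemma~\ref{radon}. So the pairing of $\eta$ with any flat section of $\mathcal{H}$ is a single-valued function on $\Lambda$. Choose a point $q\notin D$ and a sextic $h_1$ such that $f+\omega^2h_1=0$ has an ordinary node at $q$. For $h'$ near $h_1$ we can write $f+\omega^2h'=\tau(h')-x_1^2-x_2^2$ in local coordinates near $q$, where $\tau(h_1)=0$ and $d\tau\neq 0$. The anti-invariant part of the class of the vanishing sphere lies in $\mathcal{H}_{h'}$. Since $\omega(q)\neq 0$, the period of $\eta$ over this sphere is $\sqrt{\tau}$ times a unit. This is not single-valued. Hence $\mathcal{V}$ is constant, i.e., $\lambda$ is fixed by the monodromy.

Let $\mathcal{S}\ra\Lambda$ and $\mathcal{Y}\ra P_6$ be the total spaces of the families $S_h$ and $Y_h$. Both are smooth open subsets of a double cover of $\widetilde{\Ps}\times P_6$. By the global invariant cycle theorem \cite[4.1.1]{Del}, $\lambda$ is the restriction of a class on a smooth compactification of $\mathcal{S}\cup\mathcal{Y}$. The projection $\mathcal{Y}\ra\Li$ is a bundle of affine spaces, because the equation of $\mathcal{Y}$ is linear in $h$. So $\mathcal{Y}\ra\Ps^2\setminus D$ is a homotopy equivalence, and $\lambda|_{Y_h}$ is pulled back from $\Ps^2\setminus D$. It is therefore both invariant and anti-invariant, hence zero.

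Any compact 2-cycle in $Y_0$ can be moved into $Y_h$ for $h$ small enough, and this does not change its pairing with $\lambda$. This proves the case $h=0$.
\end{proof}

\section{Special components}\label{Spec}
In this section $m\geq 4$. Let $Z_\rho\subset\U$ be the set of $f$ such that the components of some canonical divisor on $X_f$ span a subspace of $H^2(X_f,\Q)$ of dimension at least $\rho$. This set is constructible. To see this, stratify $\U\times\Ps(P_t)$ so that the pairs (surface, canonical divisor) are topologically locally trivial over each stratum.

\begin{proof}[Proof of Theorem~\ref{MainSupport}] Let $f\in\B$ be generic. Since $X_f$ is smooth we have $\fa=P$. By Proposition~\ref{exists}, for every primitive class $\lambda$ of type $(1,1)$ we have
\[ U(f,\gamma)=\{\omega\in P_t\mid \omega P_d\subset TP_t\}. \]
This space does not depend on $\lambda$, and it is non-zero. Take a non-zero element $\omega$. By Proposition~\ref{support} every such $\lambda$ vanishes outside the canonical divisor $\omega=0$. Hence $\lambda$ is a rational combination of the components of this divisor. The same is true for $H$, since $t>0$.

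Let $\rho$ be the Picard number of $X_f$, which is also that of the very general member of $Z$. We have shown that $Z_\rho$ contains all generic points of $\B$. Being constructible, it contains a dense open subset of $Z$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{MainHarris}] Let $Z$ be a special component, with a branch $\beta$ that is an irreducible component of $\NL(\lambda)$. Let $f$ be a very general point of $\beta$, and let $\rho$ be the Picard number of $X_f$. By Theorem~\ref{MainSupport}, $Z$ lies in an irreducible component $Z'$ of the closure of $Z_\rho$ in $\U$. Let $\beta'$ be a branch of $Z'$ at $f$ that contains $\beta$. The rational classes which are of type $(1,1)$ on all of $\beta'$ form a subspace of $\NS(X_f)\otimes\Q$ of dimension at least $\rho$. This subspace is therefore everything, and it contains $\lambda$. So $\beta'=\beta$ and $Z'=Z$. There are finitely many possibilities for $\rho$, and for each of them finitely many for $Z'$.
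\end{proof}

\section{The lower bound}\label{Lower}
The following well-known families show that our results are sharp.

\begin{Prop}\label{examples} Suppose $m\geq 4$ and $1\leq e\leq m$. The closure in $\U$ of the set of forms $g^2+ab$ with $\deg a=e$ is a component of the Noether-Lefschetz locus, of codimension $p-\dim P_{t-e}$. In particular it is special for $e\leq t$. For $e>t$ the conclusion of Theorem~\ref{MainSupport} fails on this component.
\end{Prop}

\begin{proof} For general $a,b,g$ the surface $X_f$ is smooth, and $I=(a,b,g)$ is a complete intersection with socle in degree $s$. The tangent space to our family is $I_d$, which has codimension $h_I(d)=h_I(t)=p-\dim P_{t-e}$.

Let $\lambda$ be the difference of the classes of the two curves $a=w\pm g=0$. Then $\lambda^2=2e^2-4em\neq 0$. The forms $v\Omega/w^3$ span the primitive part of $F^1H^2(X_f)$ (see \cite{Ste}), so $\ell_1\neq 0$. By (\ref{GM}) the Zariski tangent space to $\NL(\lambda)$ is $(\Ann\ell_1)_d$. Hence $\ell_1$ kills $I_dP_t=I_s$, which implies $\Ann\ell_1=I$. So our family is a component.

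If $\lambda$ is supported on the canonical divisor $\omega=0$, then it remains algebraic along $f+\omega P_{d-t}$. This gives $\omega\ell_1=0$, so $\omega\in I_t$. For $e>t$ we have $I_t=0$.
\end{proof}

\begin{Prop}\label{lower} For every $m\geq 1$ we have $\dim Q_m\geq 3m(m+3)/2$.
\end{Prop}

\begin{proof} Consider the map $(a,b,c)\mapsto a^2+b^2+c^2$ on triples of real forms of degree $m$. The kernel of its differential at $(x^m,y^m,z^m)$ is spanned by the three Koszul relations. So the rank at this point is $3\dim P_m-3=3m(m+3)/2$.
\end{proof}

\section{The upper bound}\label{Upper}
Proposition~\ref{support} concerns primitive classes with rational coefficients. For sums of squares we need an integral class, which may also involve contracted curves. We first show that the relevant curves survive in the family $S_h$. The notation is that of Section~\ref{Mon}.

\begin{Lem}\label{split} Let $E\subset\widetilde{\Ps}$ be an exceptional curve whose inverse image in $S_0$ has two components $E^+$ and $E^-$. Then for small $h$ the curves $E^\pm$ deform to the components of the inverse image of $E$ in $S_h$.
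\end{Lem}

\begin{proof} By assumption $\tilde f|_E$ is a non-zero square. The bundle $H$ is trivial on $E$, and $h$ is constant on $E$. So it suffices to show that $\tilde\omega^2|_E$ is a constant multiple of $\tilde f|_E$. We may assume $\tilde\omega|_E\neq 0$, i.e., $v_E(\omega)=v_E(N)$.

Since $\omega P_d\subset TP_t$, Lemma~\ref{derlem} gives
\begin{equation}\label{val} v(\omega)\geq v(f)+v(\fm)-A(v) \end{equation}
for every valuation $v$ as in that lemma. For $v=v_E$ we obtain $v_E(N)\geq 2v_E(N)-v_E(K)$. Hence $n_i=1$ for every $i$ with $E\subset E_i^*$. It follows that the degree $-2N\cdot E$ of $\tilde f|_E$ is 0 or 2. In degree 0 there is nothing to prove.

In degree 2 no point of $E$ has been blown up, and the smooth branch curve is tangent to $E$. Hence the point $q$ whose blow-up produced $E$ was an ordinary cusp of the branch curve at that stage. In local coordinates $x_1,x_2$ at $q$ we have, up to a unit, $f=e^2(x_2^2-x_1^3)$. Here $e$ is a local equation of the relative canonical divisor at that stage, because the earlier $n_i$ that matter at $q$ are equal to 1. Let $v$ be the monomial valuation with $v(x_1)=2$ and $v(x_2)=3$. It occurs in the normal crossing resolution, and
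\[ v(f)=2v(e)+6,\qquad A(v)=v(e)+5,\qquad v(\fm)\geq 2. \]
So (\ref{val}) gives $v(\omega/e)\geq 3$. The linear part of $\omega/e$ is therefore a multiple of $x_2$. Thus $\tilde\omega^2|_E$ and $\tilde f|_E$ are both multiples of $x_2^2$.
\end{proof}

\begin{Thm}\label{notsum} Let $Z$ be as in Assumption~\ref{ass}, and suppose that $Z$ is defined over $\R$. If $f\in\B$ is real and generic, then $f\notin Q_m$.
\end{Thm}

\begin{proof} Let $\sigma$ be the anti-holomorphic involution $(x,y,z,w)\mapsto(\bar x,\bar y,\bar z,-\bar w)$. It lifts to $S_f$, and it acts on rational functions by $\sigma(g)=\overline{g\circ\sigma}$. By a \emph{lift} of $\sigma$ to a complex line bundle we mean a continuous map $J$ of the total space which covers $\sigma$ and is an antilinear isomorphism on each fiber.

Suppose that $r^2f=a^2+b^2+c^2$. As in \cite{CT}, we attach a line bundle to this identity. Since $f$ is not a square, $\phi=(a+ib)/(c+rw)$ is a non-zero rational function on $S_f$. It satisfies $\phi\,\sigma(\phi)=-1$. If $\Delta$ is its divisor of zeroes, then $\dv\phi=\Delta-\sigma\Delta$. The formula $g\mapsto\sigma(g)/\phi$ defines a lift $J$ of $\sigma$ to $L=\str(\Delta)$, with $J^2=-1$. Put $\xi=c_1(L)$. Then $\sigma^*\xi=-\xi$.

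In rational cohomology write $\xi=\xi^++\epsilon+\lambda$. Here $\xi^+$ is invariant, $\epsilon$ is a combination of classes $E^+-E^-$ as in Lemma~\ref{split}, and $\lambda$ is primitive of type $(1,1)$. We have $\sigma^*\lambda=-\lambda$. After averaging, the dual cycle $\gamma$ satisfies $\sigma_*\gamma=-\gamma$. Then $\ell_1(\bar v)=\overline{\ell_1(v)}$, so $U(f,\gamma)$ is stable under complex conjugation. By Proposition~\ref{exists} it contains a non-zero real form $\omega$.

Apply Section~\ref{Mon} to this $\omega$, and choose a small real $h\in\Lambda$ that is general in the Zariski topology. The surfaces $S_h$ and $S_0$ are $\sigma$-equivariantly diffeomorphic. So we can regard $(L,J)$ as a topological line bundle with a lift on $S_h$. By Lemma~\ref{split} the class $\epsilon$ is supported over $D$. By Proposition~\ref{support} the class $\lambda$ vanishes on $Y_h$. Hence $\xi|_{Y_h}$ is invariant in rational cohomology, and a non-zero multiple of it is pulled back from $\Ps^2\setminus D$. In particular, this multiple extends to $\Li$.

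The map (\ref{cone}) has finite fibers, and $\Li$ is a smooth connected threefold. By the Lefschetz theorem of Goresky and MacPherson \cite[Part II, \S1.2]{GM}, the pair $(\Li,Y_h)$ is 2-connected for general $h$. It follows that $Y_h$ is connected, that $H^1(\Li,\Z)\ra H^1(Y_h,\Z)$ is bijective, and that $H^2(\Li,\Z)\ra H^2(Y_h,\Z)$ is injective with torsion-free cokernel. So $L|_{Y_h}$ itself extends to a topological line bundle $L'$ on $\Li$. The involution $\sigma$ acts on $\Li$, and $\sigma^*c_1(L')=-c_1(L')$ by injectivity. Hence $\sigma$ has a lift $J'$ to $L'$.

On $Y_h$ the lifts $J$ and $J'$ differ by a continuous function to $\C^*$. By the statement on $H^1$ this function extends to $\Li$. So we may assume that $J'=J$ on $Y_h$. Then $J'^2$ is multiplication by a function $\chi\colon\Li\ra\C^*$ with $\chi\circ\sigma=\bar\chi$ and $\chi|_{Y_h}=-1$. Using the statement on $H^1$ once more, we can write $\chi=\exp\psi$ with $\psi|_{Y_h}=\pi i$. The function $\psi\circ\sigma-\bar\psi$ is continuous with values in $2\pi i\Z$, so it equals $2\pi i$ everywhere.

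Now $\sigma$ has a fixed point on $\Li$: take a real point outside $D$, and $w=0$. At this point $\psi$ has imaginary part $\pi$, so $\chi<0$. This is impossible, because the square of an antilinear automorphism of a complex line is a positive number.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainSquares}] By Proposition~\ref{lower} it remains to show that $\dim Q_m\leq 3m(m+3)/2$. For $m\leq 2$ the right hand side equals $\dim P_{2m}$. Let $m\geq 3$, and assume the result for smaller $m$.

If $f\in Q_m$ is not square-free, then $f=g^2f'$ with $g$ real of degree $k\geq 1$. For $k<m$ we have $f'\in Q_{m-k}$. These forms make up a set of dimension at most
\[ \frac{k(k+3)}2+\frac{3(m-k)(m-k+3)}2<\frac{3m(m+3)}2. \]
For $k=m$ they make up a set of dimension $\dim P_m$, which is also less than this bound.

Suppose that the square-free forms in $Q_m$ contain a semialgebraic set of codimension less than $p$. Then they contain a connected Nash submanifold $\Sigma$ of codimension less than $p$. Its Zariski closure $Z\subset P_d$ is irreducible and defined over $\R$, and $\dim_\C Z=\dim_\R\Sigma$. Choose the ball $\B$ around a point of $\Sigma\cap Z^\circ$. A proper analytic subset of $\B$ meets $\Sigma$ in a nowhere dense subset. By Baire's theorem $\Sigma\cap\B$ contains a generic point. This contradicts Theorem~\ref{notsum}.
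\end{proof}

\section{Concluding remarks}\label{Concl}

\begin{Rem} By Theorem~\ref{MainSquares}, almost every real affine subspace of $P_{2m}$ of dimension $p-1$ is disjoint from $Q_m$. So for $m\geq 3$ there are convex sets of positive forms, of dimension $p-1$, in which every member needs four squares.
\end{Rem}

\begin{Rem} The proof of Proposition~\ref{constant} needs $\omega^2$ to have smaller degree than $f$. For double planes the difference is always 6. For surfaces of degree $n$ in $\Ps^3$ the corresponding condition is $2(n-4)<n$. This gives $n\leq 7$, the range considered in \cite{Voi89} and \cite{Voi90}. So our results do not conflict with the counterexamples in \cite{Voi91}.
\end{Rem}

\begin{Rem} Corollary~\ref{MainHarris} counts subvarieties and not scheme structures. For surfaces in $\Ps^3$, Dan \cite{Dan} showed that one subvariety can carry infinitely many of the scheme structures $\NL(\lambda)$.
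\end{Rem}

\begin{Rem} By Theorem~\ref{MainSupport}, the very general member of a special component has its extra classes generated by plane curves of total degree at most $m-3$ that split in the double cover. We have not determined which configurations of such curves give a special component. In particular, we do not know how the number of special components grows with $m$.
\end{Rem}

\end{document}
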